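\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\XX}{\mathbb X}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\ds}{\operatorname{dist}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\wt}{\widetilde}

\title{Oscillating lattice systems at arbitrary temperature.\\
Propagation speed, dynamics and states of anharmonic crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
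\maketitle

\begin{abstract}
For lattices of harmonic oscillators with bounded interactions, Buchholz constructed regular equilibrium states on the resolvent algebra at high temperatures. The restriction on the temperature is removed here, and the theory is extended to quantum anharmonic crystals. These consist of oscillators in a confining polynomial potential of degree at least four, coupled by harmonic forces of any strength; the lattice $\phi^4$ model in any dimension is an example. They are shown to obey Lieb--Robinson bounds with a finite velocity in operator norm, without any assumption on the state. Their dynamics has a thermodynamic limit in norm, with regular primary KMS states at all temperatures and regular pure ground states. It turns the algebra generated by the local compact operators into a C*-dynamical system precisely if the degree is at least six.
\end{abstract}

\section{Introduction}

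The resolvent algebra $\cR$ of Buchholz and Grundling \cite{BuGr} is a C*-algebra of canonical variables which admits interacting dynamics. In \cite{Bu}, Buchholz applied it to harmonic oscillators on $\ZZ^d$ whose nearest neighbors interact through a potential $V\in C_0(\RR^d)$. He proved that the dynamics has a thermodynamic limit in norm, and that the subalgebra $\cK\subset\cR$ generated by the local compact operators becomes a C*-dynamical system. He also obtained regular pure ground states and, if $\beta\|V\|$ is small, regular primary KMS states.

The present article improves on these results in two directions. First, we show that the KMS states exist for all $\beta>0$. The argument for this is short. Second, and this takes up most of the article, we treat unbounded interactions, namely the anharmonic crystals
\[
H=\sum_x\big(\tfrac12P_x^2+U(Q_x)\big)-\sum_{\{x,y\}}J_{xy}Q_xQ_y .
\]
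Here $U$ is any polynomial of degree $2k\ge4$ which is bounded below, and the nearest neighbor couplings $J_{xy}$ are merely assumed to be uniformly bounded. An algebraic treatment of such crystals was proposed as a problem in \cite{Bu} and \cite{KaMa}. We prove that the dynamics $\alpha^\Lambda$ in any finite region $\Lambda$ satisfies
\begin{equation}\label{LR}
\big\|[\alpha^\Lambda_t(Q_x),Q_y]\big\|\le C\,e^{v|t|-\kappa\ds(x,y)},
\end{equation}
where $\kappa>0$ is arbitrary and $C,v$ do not depend on $\Lambda$ (Proposition~\ref{pLR}). The thermodynamic limit exists on $\cK$ in norm. For $k\ge3$ it acts on $\cK$ by automorphisms, pointwise norm continuously (Proposition~\ref{pDyn}). For $k=2$ it acts on a larger quasi-local algebra. In all these cases there are regular primary KMS states at every temperature and regular pure ground states (Propositions~\ref{pKMS} and~\ref{pGS}). Both thresholds are sharp: for $k=2$ the algebra $\cK$ is not stable, and for $k=1$ the norm limit fails to exist.

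Let us compare this with earlier work. Kanda and Matsui \cite{KaMa} proved existence and uniqueness of regular KMS states for chains with rapidly decreasing smooth potentials. Bounds of Lieb--Robinson type \cite{LiRo} in operator norm are known for bounded interactions, and for harmonic lattices with perturbations having bounded second derivatives \cite{NRSS,NSSSZ,ALN}. Kanda \cite{Ka} has shown that, in the presence of harmonic couplings, such perturbed dynamics need not preserve the resolvent algebra. For polynomial $U$, equilibrium has been described through Green's functions and path measures \cite{PaYo,AKKR}, which avoids the construction of an automorphic time evolution. Very recently, Lemm and Siebert \cite{LeSi} obtained a Lieb--Robinson bound for the lattice $\phi^4$ model which holds in initial states of bounded on-site energy, and polynomial and almost linear light cones for this model are derived in \cite{LC}. State dependent bounds also underlie the construction of KMS states for Bose--Hubbard models in \cite{DLL} and the results on classical crystals in \cite{BCDM}. To our knowledge, neither a state independent bound such as \eqref{LR} nor the norm convergence of the dynamics was known for harmonically coupled oscillators in any polynomial potential of degree at least four.

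The idea behind the proof is as follows. An oscillator of amplitude $\mu$ has a frequency of order $\mu^{k-1}$. The force which it exerts on its neighbors is of order $\mu$, but the time integral of this force is only of order $\mu^{2-k}$. For $k\ge2$ it can therefore be absorbed into a bounded shift of the neighboring momenta. We take this device from Hairer and Mattingly \cite{HaMa}, who used it for classical chains coupled to heat baths and identified the special role of $k=2$. Here any number of oscillators may be highly excited, so the shift at one site depends on the shifts at all the others. We construct these shifts recursively, removing one site at a time. After the shift, an oscillator of amplitude $\mu$ is subject to forces of order $\mu$ at most. If variations of its phase are weighted with $\mu$ and relative variations of its energy with $\mu^k$, such forces propagate variations at a rate which is independent of $\mu$.

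Sec.~2 introduces the models and supplies three lemmas on a single oscillator. Sec.~3 contains the propagation bounds and the construction of the dynamics. Equilibrium and ground states are treated in Secs.~4 and~5, and the sharpness of the thresholds in Sec.~6. We close with some questions which remain open.

\section{Preliminaries}

Let $\XX$ be a countable connected graph in which each site has at most $\Delta$ neighbors, for example $\ZZ^d$. The letter $\Lambda$ denotes finite subsets. We put $\cH_\Lambda=\bigotimes_{x\in\Lambda}L^2(\RR^\nu)$ and denote the C*-inductive limit of the algebras $\cB(\cH_\Lambda)$ by $\cB(\XX)$. It contains the resolvent algebra $\cR(\XX)$, generated by the resolvents of finite real linear combinations of positions and momenta. The latter contains the separable algebra $\cK(\XX)$, generated by $1$ and the compact operators at the individual sites \cite{BuGr,Bu}.

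A state on $\cB(\XX)$ is \emph{locally normal} if it is given by a density matrix on each $\cB(\cH_\Lambda)$. Its GNS representation $\pi$ is then normal on these algebras. Hence it is regular on $\cR(\XX)$, and $\pi(\cK(\XX))''=\pi(\cR(\XX))''=\pi(\cB(\XX))''$. So the terms primary and pure have the same meaning for all these algebras.

The Hamiltonians are $H_\Lambda=\sum_{x\in\Lambda}h_x+\sum_{\{x,y\}\subset\Lambda}V_{xy}$, where the second sum runs over edges. We consider two classes of models.
\begin{itemize}
\item[(H)] The models of \cite{Bu}: $\XX=\ZZ^d$, $\nu=d$, $h=\frac12(P^2+\varpi^2Q^2)$ and $V_{xy}=V(Q_x-Q_y)+V(Q_y-Q_x)$, with $\varpi>0$ and real $V\in C_0(\RR^d)$.
\item[(A)] The anharmonic crystals: $\nu=1$, $h=\frac12P^2+U(Q)$ and $V_{xy}=-J_{xy}Q_xQ_y$, with real $J_{xy}=J_{yx}$ and $|J_{xy}|\le J$. Here $U$ is a real polynomial of degree $2k\ge4$ with positive leading coefficient. Adding a constant, we assume $U\ge1$.
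\end{itemize}
We put $J_{xy}=0$ if $\{x,y\}$ is not an edge. Springs $(Q_x-Q_y)^2$ on $\ZZ^d$ are covered by absorbing the squares into $U$. In both classes $e^{-\beta h}$ is of trace class, and the interaction is infinitesimally bounded relative to $\sum h_x$. Commutators with unbounded operators are understood as forms on the algebraic tensor product of the Schwartz spaces, which is a core for the Hamiltonians and positions. We put $\alpha^\Lambda_t=\operatorname{Ad}e^{itH_\Lambda}$.

\medskip\noindent\textbf{Definition:} $\cA(\XX)$ is the set of all $A\in\cB(\XX)$ for which $\alpha_t(A)=\lim_{\Lambda\nearrow\XX}\alpha^\Lambda_t(A)$ exists in norm, uniformly for $t$ in compact sets.
\medskip

This is a C*-algebra. Since $\|\alpha^\Lambda_t(\alpha_s(A))-\alpha^\Lambda_{t+s}(A)\|=\|\alpha_s(A)-\alpha_s^\Lambda(A)\|$, the maps $\alpha_t$ form a group of automorphisms of it. For the class (H) it is proved in \cite[Lem.~3.3, Prop.~3.4]{Bu} that $\cR(\XX)$ is contained in $\cA(\XX)$ and is stable under $\alpha$. For the class (A) we must show that $\cA(\XX)$ is large. Up to the end of Sec.~3 we deal with this class only, beginning with a single site.

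\subsection{Scales}

The scales $\lambda,\mu,\rho\ge1$ are powers of $2$. For a Schwartz function $f(q,p)=\int\hat f(\zeta)e^{i(\xi q+\eta p)}d\zeta$, where $\zeta=(\xi,\eta)$, we put
\[
\Op_\mu(f)=\int\hat f(\zeta)\,W_\mu(\zeta)\,d\zeta,\qquad W_\mu(\zeta)=e^{i(\xi Q/\mu+\eta P/\mu^k)} .
\]
This is Weyl quantization with $\hbar=\mu^{-k-1}$, which we also apply to polynomials. The notation $O_\mu(c)$ stands for an operator $c\Op_\mu(f)$, where $f$ remains in a bounded subset of Schwartz space as the parameters vary. Its norm is at most $Cc$. Constants $C$ may depend on $U$, on such bounded sets, and later on $J,\Delta,\kappa$. They never depend on scales or regions.

We use the Moyal expansion \cite[Ch.~4]{Zw}. Let $f,g$ vary in bounded sets of Schwartz functions; one of them may instead be a polynomial of bounded degree with bounded coefficients. Then, for each $n$,
\[
\Op_\mu(f)\Op_\mu(g)=\sum_{j<n}\hbar^j\Op_\mu(c_j(f,g))+O_\mu(\hbar^n).
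\]
Here $c_j$ is bilinear in the derivatives of order $j$, with $c_j(g,f)=(-1)^jc_j(f,g)$, $c_0=fg$ and $c_1=\frac i2\{f,g\}=\frac i2(\partial_qf\,\partial_pg-\partial_pf\,\partial_qg)$.

Let $E_\mu(q,p)=p^2/2+\mu^{-2k}U(\mu q)$, and let $\dot f=\{f,E_\mu\}$ be the derivative along its Hamiltonian flow $\mathsf F^\mu_s$. For $T=\Op_\mu(f)=O_\mu(1)$ the expansion gives
\begin{equation}\label{hcomm}
i[h,T]=\mu^{k-1}\Op_\mu(\dot f)+O_\mu(\mu^{-k-3}),\qquad [Q,T]=O_\mu(\mu^{-k}),\qquad [P,T]=O_\mu(\mu^{-1}).
\end{equation}
For $m=1,k,2k$ we write $S_m=Q,P,h$ and $g_{m,\mu}=q,p,E_\mu$, respectively. Thus $S_m=\mu^m\Op_\mu(g_{m,\mu})$.

Fix a smooth real function $\vartheta$ which equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. Put $\psi(E)=\vartheta(E)-\vartheta(4^kE)$, and fix a real $\chi\in C_c^\infty(0,\infty)$ which equals $1$ near $[4^{-k},2]$. The compositions of these functions with $E_\mu$ are denoted by $\vartheta_\mu,\psi_\mu,\chi_\mu$. The set $\{4^{-k}\le E_\mu\le2\}$, which supports $\psi_\mu$, is called the \emph{shell}. We put
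\[
\Theta_\mu=\Op_\mu(\vartheta_\mu),\qquad X_\mu=\Op_\mu(\chi_\mu),\qquad Y_\mu=(1+\mu^{-2k}h)^{-1}.
\]
Both $\Theta_\mu$ and $Y_\mu$ are compact and tend strongly to $1$. From $h\ge P^2/2$ and $h^2\ge U^2-U''/2$ one obtains
\begin{equation}\label{Ybound}
\|PY_\mu\|\le C\mu^k,\qquad \|Q^jY_\mu\|\le C\mu^j\quad(0\le j\le2k).
\end{equation}
Strongly on the domain of $h$ we have
\begin{equation}\label{dyadic}
S_m=\lambda^m\Op_\lambda(g_{m,\lambda}\vartheta_\lambda)+\sum_{\mu>\lambda}\mu^m\Op_\mu(g_{m,\mu}\psi_\mu).
\end{equation}
Indeed, the sum up to $\rho$ telescopes to $\rho^m\Op_\rho(g_{m,\rho}\vartheta_\rho)=\Theta_\rho S_m+O_\rho(\rho^{-1})$; for $m=2k$ one uses $\dot\vartheta_\rho=0$. Likewise $1=\Theta_\lambda+\sum_{\mu>\lambda}\Op_\mu(\psi_\mu)$.

Next, $X_\mu=\mu^{-2k}h\Op_\mu(\chi_\mu/E_\mu)+O_\mu(\hbar^2)$. Hence $\|h^{-1}X_\mu\|\le C\mu^{-2k}$, while $\|hX_\mu\|\le C\mu^{2k}$. Consequently
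\begin{equation}\label{XY}
\|Y_\lambda X_\mu\|+\|X_\lambda X_\mu\|\le C(\lambda/\mu)^{2k},\qquad\lambda\le\mu .
\end{equation}
By Schur's test the operator matrix $(X_\lambda X_\mu)$ is bounded, so $\sum_\mu\|X_\mu\Psi\|^2\le C\|\Psi\|^2$. It follows that
\begin{equation}\label{orth}
\Big\|\sum_\mu X_\mu A_\mu X_\mu\Big\|\le C\sup_\mu\|A_\mu\|,
\end{equation}
with strong convergence, also if the $A_\mu$ act on further tensor factors. If the symbol of $T=O_\mu(1)$ is supported in the shell, then for every $n$
\begin{equation}\label{local}
T=X_\mu TX_\mu+O_\mu(\mu^{-n}).
\end{equation}

The function $E_\mu$ is a polynomial in $1/\mu$, with limit $E_\infty=p^2/2+u_0q^{2k}$, $u_0>0$. From now on all scales are so large that the level sets of $E_\mu$ near $\operatorname{supp}\chi_\mu$ are single regular periodic orbits. Their angular frequency $\Omega_\mu>0$ and the flow are jointly smooth in $(q,p)$ and $1/\mu$, including $1/\mu=0$. So a smooth function $f$ supported in the shell has a Fourier decomposition
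\[
f=\sum_{n\in\ZZ}f^{(n)},\qquad f^{(n)}=\frac1{2\pi}\int_0^{2\pi}e^{-in\theta}f\circ\mathsf F^\mu_{\theta/\Omega_\mu}\,d\theta,\qquad \dot f^{(n)}=in\Omega_\mu f^{(n)}.
\]
If $f$ varies in a bounded set, then so does $(1+|n|)^jf^{(n)}$ for each $j$, uniformly in $n$ and $\mu$. We define
\[
Z_\mu=\Op_\mu(\chi_\mu\Omega_\mu),\qquad
\phi_\mu=\sum_{n\ne0}\frac{(q\psi_\mu)^{(n)}}{in\Omega_\mu},\qquad
\Phi_\lambda=\sum_{\mu>\lambda}\mu^{2-k}\Op_\mu(\phi_\mu).
\]
The last operator is a time integral of the part of $Q$ with amplitude larger than $\lambda$.

\begin{lemma}\label{lPhi}
The operator $\Phi_\lambda$ is selfadjoint, satisfies $\|\Phi_\lambda\|\le C\lambda^{2-k}$, and is compact if $k\ge3$. There is a number $q_*\in\RR$ such that
\[
i[h,\Phi_\lambda]=Q+R_\lambda,\qquad R_\lambda=-q_*+O_\lambda(\lambda)+\sum_{\mu>\lambda}O_\mu(\mu^{-1}).
\]
\end{lemma}

\begin{proof}
The symbols $\phi_\mu$ are real. Strong convergence and the norm bound follow from \eqref{orth} and \eqref{local}. For $k\ge3$ the series of compact operators converges in norm.

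Choose $q_*$ such that $U(q+q_*)$ has no term of degree $2k-1$. In the variable $q'=q-q_*/\mu$, the potential in $E_\mu$ differs from the even function $u_0(q')^{2k}$ by a polynomial with coefficients of order $\mu^{-2}$. Hence the orbit average of $q'$ is of order $\mu^{-2}$, together with all its derivatives. Since $\dot\phi_\mu=q\psi_\mu-(q\psi_\mu)^{(0)}$, relation \eqref{hcomm} gives
\[
i[h,\mu^{2-k}\Op_\mu(\phi_\mu)]=\Op_\mu((\mu q-q_*)\psi_\mu)+O_\mu(\mu^{-1}).
\]
Now sum over $\mu>\lambda$ and use \eqref{dyadic} and the corresponding decomposition of $1$.
\end{proof}

\subsection{Two seminorms}

We fix an exponent $\sigma\in\{1,0,-\frac12\}$, the last value being admitted only if $k\ge3$. Thus $\sigma+k-2\ge0$. The three values will yield, in this order, the bound \eqref{LR}, the thermodynamic limit and the stability of $\cK(\XX)$. We also fix a lowest scale $\lambda_0$. It has to be large in Lemmas~\ref{lLN}, \ref{lShift} and~\ref{lMaster}, and it is essential that the constants $C$ do not depend on it.

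\medskip\noindent\textbf{Definition:} For a bounded operator $B$ on the tensor product of $L^2(\RR)$ with any Hilbert space, let
\[
L(B)=\sup_{\lambda\ge\lambda_0}\lambda^\sigma\max\Big\{\lambda^{k-2}\|[\Phi_\lambda,B]\|,\ \max_{m=1,k,2k}\lambda^{-m}\|Y_\lambda[S_m,B]Y_\lambda\|\Big\}.
\]
Let $N(B)$ be the supremum of the norms of the commutators of $B$ with the following \emph{test operators}, where $m\in\{1,k,2k\}$, $\mu>\lambda_0$ and $n\in\ZZ$:
\begin{itemize}
\item[(a)] $\lambda_0^\sigma\Op_{\lambda_0}(g_{m,\lambda_0}\vartheta_{\lambda_0})$;
\item[(b)] $\mu^\sigma(1+n^2)\Op_\mu(f^{(n)})$, where $f=g_{m,\mu}\psi_\mu$ or $f=\phi_\mu$;
\item[(c)] $\mu^{\sigma+k-1}X_\mu$ and $\mu^{\sigma+k-1}Z_\mu$.
\end{itemize}

By \eqref{Ybound} and Lemma~\ref{lPhi}, the maximum in the definition of $L$ is at most $C\|B\|$. In particular, $L(B)\le C\|B\|$ if $\sigma\le0$. In general both seminorms may be infinite. They are lower semicontinuous in the weak operator topology. The seminorm $L$ controls commutators with arbitrary smooth observables, whereas $N$ is adapted to the dynamics.

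\begin{lemma}\label{lLip}
There is a continuous seminorm $|\cdot|$ on Schwartz space, independent of the scales, such that $\|[\Op_\lambda(f),B]\|\le|f|\,\lambda^{-\sigma}L(B)$ for $\lambda\ge\lambda_0$.
\end{lemma}

\begin{proof}
We drop the index $\lambda$. One has $\Op(f)=Y\Op(f')Y$, where $f'$ arises from $f$ by Moyal multiplication with $1+E_\lambda$ from both sides. The maps $f\mapsto f'$ are equicontinuous. Moreover, $[Y,B]=-\lambda^{-2k}Y[h,B]Y$ has norm at most $\lambda^{-\sigma}L(B)$. It remains to estimate $Y[\Op(f'),B]Y$.

Conjugation with $W(\zeta)$ translates $Q/\lambda$ and $P/\lambda^k$ by at most $|\zeta|$. So \eqref{Ybound} implies $\|Y^{-1}W(\zeta)Y\|\le C(1+|\zeta|)^{2k}$. We insert this bound and its adjoint into
\[
Y[W(\zeta),B]Y=i\int_0^1YW(s\zeta)\,[\xi Q/\lambda+\eta P/\lambda^k,B]\,W((1-s)\zeta)Y\,ds
\]
and obtain $\|Y[W(\zeta),B]Y\|\le C(1+|\zeta|)^{4k+1}\lambda^{-\sigma}L(B)$. Integration against the Fourier transform of $f'$ completes the proof.
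\end{proof}

\begin{lemma}\label{lLN}
There is a constant $C_1\ge1$ such that, for all sufficiently large $\lambda_0$, one has $L(B)\le C_1N(B)$ whenever $L(B)<\infty$.
\end{lemma}

\begin{proof}
Write $L=L(B)$ and $N=N(B)$. Let $T_\mu=\Op_\mu(f)$ with $f$ as in (b). Summation over $n$ gives $\mu^\sigma\|[T_\mu,B]\|\le CN$. By \eqref{local}, the Leibniz rule and Lemma~\ref{lLip},
\begin{equation}\label{split}
\mu^\sigma[T_\mu,B]=X_\mu A_\mu X_\mu+A'_\mu X_\mu+X_\mu A''_\mu+A'''_\mu ,
\end{equation}
where $A_\mu=\mu^\sigma[T_\mu,B]$, $A'_\mu=\mu^\sigma[X_\mu,B]T_\mu$, $A''_\mu=\mu^\sigma T_\mu[X_\mu,B]$, and
\[
\|A_\mu\|\le CN,\qquad \|A'_\mu\|+\|A''_\mu\|\le C\mu^{1-k}N,\qquad\|A'''_\mu\|\le C\mu^{-2k-2}L .
\]
In view of \eqref{orth}, any sum over $\mu>\lambda_0$ of the operators \eqref{split}, with coefficients in $[0,1]$, has norm at most $CN+C\lambda_0^{-1}L$. This applies to $\lambda^{\sigma+k-2}[\Phi_\lambda,B]$, where the coefficients are $(\lambda/\mu)^{\sigma+k-2}$, $\mu>\lambda$.

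In $\lambda^{\sigma-m}Y_\lambda[S_m,B]Y_\lambda$ we insert \eqref{dyadic}, starting at $\lambda_0$. The first term contributes at most $N$. The other terms are of the form \eqref{split}, with coefficients $(\mu/\lambda)^{m-\sigma}$. Those with $\mu\le\lambda$ are covered by the preceding remark. For $\mu>\lambda$ we use \eqref{XY} and $m-\sigma\le2k+\frac12$. The contribution of such a term is at most
\[
C(\mu/\lambda)^{2k+1/2}\big((\lambda/\mu)^{4k}N+(\lambda/\mu)^{2k}\mu^{1-k}N+\mu^{-2k-2}L\big)
\le C\big((\lambda/\mu+\mu^{-1/2})N+\mu^{-3/2}L\big),
\]
which is summable over powers of $2$. Altogether $L\le CN+C\lambda_0^{-1}L$, and the statement follows.
\end{proof}

\section{Dynamics}

We fix $\kappa>0$ and a region $\Lambda$, and write $H=H_\Lambda$. In order to compare two Hamiltonians later on, we work on $\cH_\Lambda\otimes\CC^2$. If $\sigma=0$, the couplings $J_{xy}$ are allowed to be real diagonal $2\times2$ matrices of norm at most $J$. For the other values of $\sigma$ they are scalars.

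Let $N_x$ be the seminorm $N$ at the site $x$. Let $L_x(B)$ be the sum of the seminorm $L(B)$ at $x$ and $\max_y\|[J_{xy},B]\|$. For $\lambda\ge\lambda_0$ we put
\[
\cL_x(B)=\max_{y\in\Lambda}e^{-\kappa\ds(x,y)}L_y(B),\qquad
\|T\|_{x,\lambda}=\|T\|+\lambda^\sigma\sup\{\|[T,B]\|:\cL_x(B)\le1\}.
\]
This norm is submultiplicative and weakly lower semicontinuous, so the operators on which it is finite form a Banach algebra. For neighbors $x,y$, selfadjoint $G$ and real $s$ one has
\begin{equation}\label{rules}
\|T\|_{x,\lambda}\le e^\kappa\|T\|_{y,\lambda},\qquad\|J_{xy}\|_{x,\lambda}\le J+1,\qquad\|e^{isG}\|_{x,\lambda}\le1+|s|\,\|G\|_{x,\lambda}.
\end{equation}
For operators at the site $x$, Lemma~\ref{lLip} gives, after enlarging the seminorm $|\cdot|$,
\begin{equation}\label{single}
\|\Op_\mu(f)\|_{x,\lambda}\le(\mu/\lambda)^{1/2}|f|,\qquad\mu\ge\lambda .
\end{equation}
Hence, by Lemma~\ref{lPhi} and the definition of $L$, there is a constant $c_0$, independent of the scales, such that at the site $x$
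\begin{equation}\label{bare}
\|\Phi_\lambda\|_{x,\lambda}\le c_0\lambda^{2-k},\qquad\|R_\lambda\|_{x,\lambda}\le c_0\lambda .
\end{equation}

Let $x\in\Sigma\subseteq\Lambda$. Then $H_\Sigma=h_x+H_{\Sigma\setminus x}-Q_xF$, where $F=\sum_{y\in\Sigma\setminus x}J_{xy}Q_y$ is the force on $x$. The next lemma shows that an approximate time integral $G$ of $F$ allows one to remove this unbounded operator from the equations of motion.

\begin{lemma}\label{lDress}
Let $G$ be a bounded selfadjoint operator on $\cH_{\Sigma\setminus x}\otimes\CC^2$, diagonal in the last factor. Assume that $i[H_{\Sigma\setminus x},G]=F+R$ and, for all $z\in\Lambda$,
\[
\|G\|_{x,\lambda}\le b\lambda^{2-k},\qquad\|R\|_{x,\lambda}\le b\lambda,\qquad\|[Q_z,G]\|_{x,\lambda}\le b .
\]
Let $\mu\ge\lambda$, let $T=O_\mu(1)$ act at $x$, and put $\wt T=e^{iQ_xG}Te^{-iQ_xG}$. With $r=(\mu/\lambda)^{1/2}$ and a constant $C_b$ which also depends on $b$, one has
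\begin{itemize}
\item[(i)] $\|\wt T-T\|_{x,\lambda}\le C_b\,r\,\mu^{-k}\lambda^{2-k}$;
\item[(ii)] $\|[Q_z,\wt T]\|_{x,\lambda}\le C_b\,r\,\mu^{-k}$ for all $z\in\Lambda$;
\item[(iii)] $\|[H_\Sigma,\wt T]-[h_x,T]\|_{x,\lambda}\le C_b\,r\,\mu^{-1}\lambda^{2-k}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $T=\Op_\mu(f)$. For a function $s\mapsto M_s$ whose values act trivially at $x$, put
\[
T\langle M\rangle=\int\hat f(\zeta)\,W_\mu(\zeta)\,M_{\eta/\mu^k}\,d\zeta .
\]
In the position variable at $x$ this operator has the kernel $T(q,q')M_{q'-q}$. Hence $Q_x\,T\langle M\rangle=(Q_xT)\langle M\rangle$. Moreover, $\wt T=T\langle D\rangle$, where $D_s=e^{-isG}$. We introduce
\[
I_s(A)=\int_0^sD_uAD_{s-u}\,du,\qquad I'_s(A)=\int_0^sD_uI_{s-u}(A)\,du,\qquad K=i[F,G].
\]
Note that $\|K\|_{x,\lambda}\le Cb$. Since $F+R$ is bounded relative to $H_{\Sigma\setminus x}$, the operator $G$ acts boundedly on the domain of $H_{\Sigma\setminus x}$ with its graph norm. On this domain Duhamel's formula gives
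\[
[H_{\Sigma\setminus x},D_s]=-I_s(F+R),\qquad[F,D_s]=-I_s(K),\qquad I_s(F)=sD_sF-I'_s(K).
\]
For $W=W_\mu(\zeta)$ and $s=\eta/\mu^k$ we have $WQ_x=Q_xW+sW$. Therefore
\begin{align*}
[H_{\Sigma\setminus x}-Q_xF,\,WD_s]&=W[H_{\Sigma\setminus x},D_s]-Q_xW[F,D_s]+sWD_sF\\
&=W\big(I'_s(K)-I_s(R)\big)+Q_xW\,I_s(K).
\end{align*}
The unbounded terms $sWD_sF$ have cancelled. Since $e^{-iQ_xG}h_xe^{iQ_xG}=h_x+P_xG+G^2/2$, integration over $\zeta$ leads to the identity
\begin{equation}\label{key}
[H_\Sigma,\wt T]=[h_x,T]\langle D\rangle+G\,[P_x,T]\langle D\rangle-T\langle I(R)\rangle+T\langle I'(K)\rangle+(Q_xT)\langle I(K)\rangle .
\end{equation}
Similarly, $[Q_x,\wt T]=[Q_x,T]\langle D\rangle$, and $[Q_z,\wt T]=-T\langle I(i[Q_z,G])\rangle$ for $z\ne x$.

Let us say that $M$ has size $a$ if $\|\partial_\eta^jM_{\eta/\mu^k}\|_{x,\lambda}\le C_{b,j}\,a\,(1+|\eta|)^5$ for all $j\ge0$. In that case
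\begin{equation}\label{size}
\|T\langle M\rangle\|_{x,\lambda}\le C_b\,r\,a .
\end{equation}
To see this, observe that $\zeta\mapsto a^{-1}\hat f(\zeta)M_{\eta/\mu^k}$ is a Schwartz function with values in our Banach algebra, with uniformly bounded seminorms. Expand it in Hermite functions of $\zeta$. The norms of the coefficients decrease faster than any power of the index, whereas each Schwartz seminorm of the Hermite functions grows polynomially. Applying \eqref{single} term by term gives \eqref{size}.

Since $\mu^{-k}\|G\|_{x,\lambda}\le b$, it follows from \eqref{rules} that $D$, $D-1$, $I(A)$ and $I'(A)$ have the sizes $1$, $\mu^{-k}\lambda^{2-k}$, $\mu^{-k}\|A\|_{x,\lambda}$ and $\mu^{-2k}\|A\|_{x,\lambda}$, respectively. Together with \eqref{hcomm} this proves (i) and (ii). For (iii), subtract $[h_x,T]=O_\mu(\mu^{k-1})$ from the first term in \eqref{key} and note that $Q_xT=O_\mu(\mu)$. Up to the factor $C_br$, the five terms are bounded by
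\[
\mu^{-1}\lambda^{2-k},\qquad\lambda^{2-k}\mu^{-1},\qquad\mu^{-k}\lambda,\qquad\mu^{-2k},\qquad\mu^{1-k}.
\]
Each of these is at most $\mu^{-1}\lambda^{2-k}$, because $\mu\ge\lambda$ and $k\ge2$.
\end{proof}

We show next that such time integrals exist, with bounds which do not depend on the region.

\begin{lemma}\label{lShift}
Let $\lambda_0$ be sufficiently large. For every $\lambda\ge\lambda_0$ and $x\in\Lambda$ there is an operator $G$ as in Lemma~\ref{lDress}, with $\Sigma=\Lambda$ and $b=\Delta(J+1)e^\kappa(c_0+1)$. Consequently, for $T=O_\lambda(1)$ at $x$,
\begin{equation}\label{dressed}
\|\wt T-T\|_{x,\lambda}\le C\lambda^{2-2k},\qquad\|[H,\wt T]-[h_x,T]\|_{x,\lambda}\le C\lambda^{1-k}.
\end{equation}
\end{lemma}

\begin{proof}
Fix $\lambda$ and put $c=c_0+1$. By induction on the number of sites in $\Sigma\subseteq\Lambda$, we construct for all $x\in\Sigma$ selfadjoint operators $\Phi^\Sigma_x$ on $\cH_\Sigma\otimes\CC^2$, diagonal in the last factor, such that $i[H_\Sigma,\Phi_x^\Sigma]=Q_x+R_x^\Sigma$ and, for all $z$,
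\begin{equation}\label{ind}
\|\Phi^\Sigma_x\|_{x,\lambda}\le c\lambda^{2-k},\qquad\|R_x^\Sigma\|_{x,\lambda}\le c\lambda,\qquad\|[Q_z,\Phi_x^\Sigma]\|_{x,\lambda}\le c .
\end{equation}
Suppose that this has been done for all proper subsets of $\Sigma$, and put
\[
G=\sum_{y\in\Sigma\setminus x}J_{xy}\,\Phi_y^{\Sigma\setminus x},\qquad\Phi^\Sigma_x=e^{iQ_xG}\,\Phi_\lambda\,e^{-iQ_xG}.
\]
Here $\Phi_\lambda$ acts at $x$, and $G=0$ if $\Sigma=\{x\}$. By \eqref{rules} and \eqref{ind}, $G$ satisfies the assumptions of Lemma~\ref{lDress} with the stated $b$. We apply that lemma to each term in the series for $\Phi_\lambda$. The series converges strongly, so commutator forms may be computed term by term. Since $k\ge2$, the resulting bounds form convergent geometric series, and we get
\[
\lambda^{k-2}\|\Phi_x^\Sigma-\Phi_\lambda\|_{x,\lambda}+\lambda^{-1}\|R^\Sigma_x-R_\lambda\|_{x,\lambda}+\|[Q_z,\Phi_x^\Sigma]\|_{x,\lambda}\le C_b\lambda^{2-2k}.
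\]
The right hand side is at most $1$ if $\lambda_0$ is large, irrespective of $\Sigma$. Then \eqref{bare} implies \eqref{ind}, which completes the induction. Relation \eqref{dressed} is the case $\mu=\lambda$ of Lemma~\ref{lDress}.
\end{proof}

We write $B_t=e^{-itH}Be^{itH}$, so that $\|[T,B_t]\|=\|[\alpha_t^\Lambda(T),B]\|$. A bounded operator $B$ is called \emph{tame} if $HB$ and $HB^*$ are everywhere defined and bounded. The following lemma is our central estimate. In it, maxima over empty sets are zero.

\begin{lemma}\label{lMaster}
Let $\lambda_0$ be sufficiently large. There is a constant $v$, independent of $\Lambda$, with the following property. Let $\Gamma\subseteq\Lambda$ contain the endpoints of all edges whose coupling is not scalar. Then, for tame $B$ and $x\in\Lambda$,
\[
L_x(B_t)\le Ce^{v|t|}\Big(\max_{y\in\Lambda\setminus\Gamma}e^{-\kappa\ds(x,y)}N_y(B)+\max_{y\in\Gamma}e^{-\kappa\ds(x,y)}\sup_{|s|\le|t|}L_y(B_s)\Big).
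\]
\end{lemma}

\begin{proof}
We first check that $L_y(B_s)$ and $N_y(B_s)$ are bounded in $s$, with a bound that may depend on $B$ and $\Lambda$. If the symbol $f$ of $T=O_\mu(1)$ is supported in $\operatorname{supp}\chi_\mu$, then $T=\mu^{-2k}\Op_\mu(f/E_\mu)h+O_\mu(\hbar)$. Hence $\|Th^{-1}\|\le C\mu^{-k-1}$, and likewise for $h^{-1}T$. So the test operators and the operators $\lambda^{\sigma+k-2}\Phi_\lambda$ and $\lambda^{\sigma-m}S_m$ become uniformly bounded when multiplied by $h^{-1}$ on either side. Since $h_yB_s$ and $h_yB_s^*$ are bounded uniformly in $s$, the claim follows.

Let $t\ge0$; negative times are treated in the same way. We use the following standard estimate, cf.\ \cite{NRSS}. If $i[H,A]=i\Xi A+A'$ with bounded $A,A'$ and bounded selfadjoint $\Xi$, then
\begin{equation}\label{ode}
\|[A,B_t]\|\le\|[A,B]\|+\int_0^t\big(\|A\|\,\|[\Xi,B_s]\|+\|[A',B_s]\|\big)ds .
\end{equation}
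Indeed, the strong derivative of $[\alpha^\Lambda_s(A),B]$ is
\[
i\alpha^\Lambda_s(\Xi)\,[\alpha^\Lambda_s(A),B]+i[\alpha^\Lambda_s(\Xi),B]\,\alpha^\Lambda_s(A)+[\alpha^\Lambda_s(A'),B],
\]
and the first term generates a unitary propagator.

Consider a test operator at a site $y$. It has the form $wT$, where $T=O_\mu(1)$ and $\mu\ge\lambda_0$. The weight is $w=\mu^\sigma$ in the cases (a), (b), and $w=\mu^{\sigma+k-1}$ in case (c). We apply \eqref{ode} to $A=\wt T$, formed with the operator $G$ of Lemma~\ref{lShift} for $\lambda=\mu$, and use \eqref{hcomm}, \eqref{single} and \eqref{dressed}.

In case (a) we take $\Xi=0$ and have $\|A'\|_{y,\mu}\le C\lambda_0^{k-1}$.

In case (c) the symbol is constant along the flow, so $[h,T]=O_\mu(\mu^{-k-3})$. We take $\Xi=0$ and have $\|A'\|_{y,\mu}\le C\mu^{1-k}$. This compensates the additional weight.

In case (b) also $nT=O_\mu(1)$, and
\[
i[h,T]=i\Xi T+O_\mu(\mu^{-2}),\qquad\Xi=n\mu^{k-1}Z_\mu .
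\]
Applying \eqref{dressed} to $nT$ gives $\|\Xi(\wt T-T)\|_{y,\mu}\le C\mu^{1-k}$. Hence $\|A'\|_{y,\mu}\le C$. Moreover, since $\mu^{\sigma+k-1}Z_\mu$ is a test operator,
\[
w\,\|A\|\,\|[\Xi,B_s]\|\le\|nT\|\,N_y(B_s)\le CN_y(B_s).
\]

In all three cases $w\|[\wt T-T,B_s]\|\le C\mu^{1-k}\cL_y(B_s)\le C\lambda_0^{-1}\cL_y(B_s)$. Taking the supremum over the test operators, we arrive at
\begin{equation}\label{gron}
N_y(B_t)\le N_y(B)+\frac C{\lambda_0}\big(\cL_y(B)+\cL_y(B_t)\big)+C\lambda_0^{k-1}\!\int_0^t\big(\cL_y(B_s)+N_y(B_s)\big)ds .
\end{equation}

Now put $n_y(s)=N_y(B_s)$ for $y\notin\Gamma$ and $n_y(s)=L_y(B_s)$ for $y\in\Gamma$. The function $u(s)=\max_ye^{-\kappa\ds(x,y)}n_y(s)$ is bounded and lower semicontinuous. Lemma~\ref{lLN} gives $L_y(B_s)\le C_1n_y(s)$. So, by the triangle inequality, $e^{-\kappa\ds(x,y)}\cL_y(B_s)\le C_1u(s)$. Let $a$ be the second maximum in the statement. We choose $\lambda_0\ge2CC_1$, with $C$ from \eqref{gron}, and put $v=2C(C_1+1)\lambda_0^{k-1}$. Then
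\[
u(s)\le a+u(0)+\tfrac12\big(u(0)+u(s)\big)+\frac v2\int_0^su(s')\,ds',\qquad0\le s\le t .
\]
Gronwall's inequality yields $u(t)\le(2a+3u(0))e^{vt}$. Since $L_x(B_t)\le C_1u(t)$, this proves the lemma.
\end{proof}

The scale $\lambda_0$ is now kept fixed. To apply the lemma to an arbitrary bounded $B$, we use the tame operators
\[
B^\rho=\Big(\prod_{y\in\Lambda}Y_{\rho,y}\Big)B\Big(\prod_{y\in\Lambda}Y_{\rho,y}\Big).
\]
They satisfy $\|B^\rho\|\le\|B\|$ and converge strongly to $B$. We claim that
\begin{equation}\label{cut}
L_x(B_t)\le\liminf_{\rho\to\infty}L_x((B^\rho)_t),\qquad\limsup_{\rho\to\infty}N_y(B^\rho)\le N_y(B).
\end{equation}
The first relation is lower semicontinuity. The second follows from the Leibniz rule, once we know that $N(Y_\rho)\to0$. By \eqref{Ybound}, the operators $[Q,Y_\rho]=-i\rho^{-2k}Y_\rho PY_\rho$ and $[P,Y_\rho]=i\rho^{-2k}Y_\rho U'(Q)Y_\rho$ have norms at most $C/\rho$. Thus $\|[T,Y_\rho]\|\le C/(\mu\rho)$ for $T=O_\mu(1)$, which settles the cases (a) and (b). For $T=X_\mu$ or $Z_\mu$ one has $\|[T,Y_\rho]\|\le\rho^{-2k}\|[h,T]\|\le C\rho^{-2k}\mu^{-k-3}$, which settles (c).

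We can now state the propagation bounds. A one-site operator is called \emph{smooth} if its integral kernel is a Schwartz function. Such operators are norm dense in the compact operators.

\begin{proposition}\label{pLR}
Consider an anharmonic crystal (A) and let $\kappa>0$. There are constants $C,v$, depending only on $U,J,\Delta,\kappa$, and for each smooth operator $A$ a constant $C_A$, such that the following holds for all $\Lambda$, all $x,y\in\Lambda$ and all $t\in\RR$.
\begin{itemize}
\item[(i)] The form $[\alpha^\Lambda_t(Q_x),Q_y]$ on the domain of $H_\Lambda$ is bounded, and
\[
\|[\alpha_t^\Lambda(Q_x),Q_y]\|\le Ce^{v|t|-\kappa\ds(x,y)} .
\]
\item[(ii)] For $\Gamma\subseteq\Lambda$ and arbitrary $B\in\cB(\cH_\Gamma)$,
\[
\|[\alpha_t^\Lambda(A_x),B]\|\le C_A\|B\|\,e^{v|t|-\kappa\ds(x,\Gamma)} .
\]
\item[(iii)] For $x\in\Lambda'\subseteq\Lambda$,
\[
\|\alpha_t^\Lambda(A_x)-\alpha_t^{\Lambda'}(A_x)\|\le C_A\,e^{v|t|-\kappa\ds(x,\Lambda\setminus\Lambda')} .
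\]
\end{itemize}
\end{proposition}

\begin{proof}
In each case we apply Lemma~\ref{lMaster} to $B^\rho$ and use \eqref{cut}.

(i) Take $\sigma=1$, $\Gamma=\emptyset$ and $B=e^{i\xi Q_y}$. For $T=O_\mu(1)$ at $y$ one has $\|[T,B]\|\le C|\xi|\mu^{-k}$ by \eqref{hcomm}. So $N_y(B)\le C|\xi|$, while $N_z(B)=0$ for $z\ne y$. Letting $\lambda\to\infty$ in the term $m=1$ of $L$, we find
\[
\|[\alpha_t^\Lambda(Q_x),e^{i\xi Q_y}]\|\le L_x(B_t)\le C|\xi|\,e^{v|t|-\kappa\ds(x,y)} .
\]
Divide by $|\xi|$ and let $\xi\to0$ in matrix elements between vectors in the domain of $H_\Lambda$.

(ii) Take $\sigma=0$. Then $N_y(B)=0$ for $y\notin\Gamma$, and $L_y((B^\rho)_s)\le C\|B\|$ for all $y$ and $s$. Since $A=\Op_{\lambda_0}(f)$ for some Schwartz function $f$, Lemma~\ref{lLip} gives $\|[A_x,B_t]\|\le|f|\,L_x(B_t)$, and the bound follows.

(iii) Take $\sigma=0$ again. On each edge which is not contained in $\Lambda'$, replace $J_{xy}$ by the matrix $\operatorname{diag}(J_{xy},0)$. The time evolution of $A_x$ is then $\alpha_t^\Lambda(A_x)\oplus\alpha_t^{\Lambda'}(A_x)$. Let $B$ exchange the two basis vectors of $\CC^2$. The norm to be estimated equals $\|[A_x,B_t]\|$, and $N_y(B)=0$ for all $y$. Now argue as in (ii), taking for $\Gamma$ the sites of $\Lambda$ at distance at most $1$ from $\Lambda\setminus\Lambda'$.
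\end{proof}

From here on the couplings are scalars and the factor $\CC^2$ is omitted. For $k\ge3$ a highly excited oscillator decouples from its neighbors. The next lemma expresses this in algebraic terms.

\begin{lemma}\label{lK}
Let $k\ge3$ and let $A$ be a smooth operator at $x\in\Lambda$. Then $\alpha^\Lambda_t(A)$ belongs to $\cK(\XX)$ and depends norm continuously on $t$.
\end{lemma}

\begin{proof}
Form $\wt A$ with the operator $G$ of Lemma~\ref{lShift} for a large scale $\lambda$. Then $\|\wt A-A\|\le\|G\|\,\|[Q,A]\|\le b\lambda^{2-k}\|[Q,A]\|$. The identity \eqref{key} holds for any smooth operator and shows that $[H,\wt A]$ is bounded. So $A$ is a norm limit of operators with norm continuous orbits, which proves the continuity.

Let $\Pi_n$ be the projection onto the first $n$ eigenvectors of $h$. Fix $y\in\Lambda$ and $t$, and let $\cB_n$ be the set of contractions $B$ on $\cH_\Lambda$ with $\Pi_{n,y}B=B\Pi_{n,y}=0$. This set is stable under taking adjoints and under $B\mapsto B^\rho$. Since $\dot\vartheta_\mu=0$, relations \eqref{hcomm} and \eqref{dressed} give $\|\alpha^\Lambda_s(\Theta_\mu)-\Theta_\mu\|\le C(1+|s|)\mu^{1-k}$ at the site $y$. Hence, for a compact operator $T$ at $y$ and $B\in\cB_n$,
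\[
\|TB_s\|\le\|T(1-\Theta_\mu)\|+\|T\|\big(C(1+|s|)\mu^{1-k}+\|\Theta_\mu(1-\Pi_n)\|\big).
\]
Choosing first $\mu$ and then $n$ large, we see that $\|TB_s\|$ and $\|B_sT\|$ tend to zero as $n\to\infty$, uniformly in $B\in\cB_n$ and $|s|\le|t|$.

Now take $\sigma=-\frac12$. The terms of scale $\lambda$ in $L_y(B_s)$ are at most $C\lambda^{-1/2}$. For fixed $\lambda$ they tend to zero in the above uniform sense, since $Y_\lambda$ and $\Phi_\lambda$ are compact. So $L_y(B_s)$ tends to zero uniformly as well. We apply Lemma~\ref{lMaster} with $\Gamma=\{y\}$, together with \eqref{cut} and Lemma~\ref{lLip}. It follows that there are numbers $\delta_n\to0$ with $\|[\alpha_t^\Lambda(A),B]\|\le\delta_n$ for all $B\in\cB_n$ which act only at $y$. The $\delta_n$ can be chosen the same for all $y\in\Lambda$.

In particular, conjugation with a one-site unitary which is the identity on the range of $\Pi_n$ changes $\alpha^\Lambda_t(A)$ by at most $2\delta_n$. Average $\alpha_t^\Lambda(A)$ over the unitary groups of the ranges of $\Pi_{n+j}-\Pi_n$ at all sites of $\Lambda$, and take a weak limit point as $j\to\infty$. The resulting operator has distance at most $2|\Lambda|\delta_n$ from $\alpha_t^\Lambda(A)$. It commutes with all these groups and therefore lies in
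\[
\bigotimes_{y\in\Lambda}\big(\cB(\Pi_nL^2(\RR))\oplus\CC(1-\Pi_n)\big)\subset\cK(\XX).
\]
Since $\cK(\XX)$ is closed, the proof is complete.
\end{proof}

\begin{proposition}\label{pDyn}
Consider an anharmonic crystal (A).
\begin{itemize}
\item[(i)] One has $\cK(\XX)\subset\cA(\XX)$. That is, the thermodynamic limit $\alpha_t$ exists pointwise on $\cK(\XX)$ in norm, uniformly for $t$ in compact sets.
\item[(ii)] The elements of $\cA(\XX)$ with norm continuous orbits form a C*-dynamical system. It is weakly dense in $\cB(\XX)$ in every locally normal representation.
\item[(iii)] If $U$ has degree at least six, then $\cK(\XX)$ is stable under $\alpha$, and $(\cK(\XX),\alpha)$ is a C*-dynamical system.
\end{itemize}
\end{proposition}

\begin{proof}
The smooth one-site operators and $1$ generate $\cK(\XX)$. So (i) follows from Proposition~\ref{pLR}(iii), and (iii) follows from (i) and Lemma~\ref{lK}.

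For (ii), let $A\in\cK(\XX)$ be local and put $A^\Lambda_\varepsilon=\varepsilon^{-1}\int_0^\varepsilon\alpha_s^\Lambda(A)\,ds$, a strong integral on $\cH_\Lambda$. By (i) these operators have a norm limit $A_\varepsilon$, uniformly in $0<\varepsilon\le1$. The functions
\[
t\mapsto\alpha^\Lambda_t(A^\Lambda_\varepsilon)=\varepsilon^{-1}\int_t^{t+\varepsilon}\alpha^\Lambda_s(A)\,ds
\]
converge uniformly on compact sets and have the Lipschitz constant $2\|A\|/\varepsilon$. So $A_\varepsilon$ lies in $\cA(\XX)$ and has a norm continuous orbit. In a locally normal representation, $A^\Lambda_\varepsilon\to A$ weakly as $\varepsilon\to0$. By the uniformity in $\varepsilon$, also $A_\varepsilon\to A$ weakly.
\end{proof}

\section{Equilibrium states}

In this section and the next we treat the classes (H) and (A) together. In both of them $\cK(\XX)\subset\cA(\XX)$, and for every $\varepsilon>0$ there is a constant $c_\varepsilon$ such that
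\begin{equation}\label{form}
\pm V_{xy}\le\varepsilon(h_x+h_y)+c_\varepsilon .
\end{equation}

Let $\omega$ be locally normal and let $A,B\in\cA(\XX)$. The function $t\mapsto\omega(A\alpha_t(B))$ is continuous, being a locally uniform limit of continuous functions. We use the KMS condition in its integrated form \cite[Prop.~5.3.12]{BrRo}:
\begin{equation}\label{KMS}
\int f(t)\,\omega(A\alpha_t(B))\,dt=\int f(t+i\beta)\,\omega(\alpha_t(B)A)\,dt,\qquad\hat f\in C_c^\infty(\RR).
\end{equation}
It implies that $\omega$ is invariant. The dynamics is then implemented by a continuous unitary group in the GNS representation, and it acts on $\pi(\cA(\XX))''=\pi(\cR(\XX))''$. We denote the convex set of locally normal KMS states by $K_\beta$.

Let $\omega^\Lambda_\beta$ be the Gibbs state of $H_\Lambda$, or its ground state if $\beta=\infty$. We extend it to $\cB(\XX)$ by placing the ground state of $h$ at all other sites. In \cite{Bu} the normality of limit states is derived from a perturbative norm estimate, which requires high temperatures. We use instead an energy bound. It rests on the stability of equilibrium under a change of the state at one site, an idea which goes back to the local thermodynamic stability of Araki and Sewell \cite{ArSe}.

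\begin{lemma}\label{lEnergy}
For $0<\beta\le\infty$ one has $\sup_\Lambda\sup_x\omega_\beta^\Lambda(h_x)<\infty$.
\end{lemma}

\begin{proof}
Let $\varrho$ be the restriction of $\omega^\Lambda_\beta$ to $\Lambda$. Choose $x\in\Lambda$ such that the finite number $e=\varrho(h_x)$ is maximal. Let $e_0\le e$ be the lowest eigenvalue of $h$. Let $\varrho'$ be the product of the marginal of $\varrho$ on $\Lambda\setminus x$ with the ground state of $h$ at $x$. By \eqref{form} with $\varepsilon=1/(16\Delta)$,
\[
\varrho(H_\Lambda)-\varrho'(H_\Lambda)\ge e-e_0-\Delta(4\varepsilon e+2c_\varepsilon)=\tfrac34e-e_0-2\Delta c_\varepsilon .
\]
If $\beta=\infty$, the left hand side is not positive and we are done. Otherwise, let $\mathsf S$ be the von Neumann entropy and $\varrho_x$ the marginal at $x$. We use, in turn, the Gibbs variational principle for $H_\Lambda$, subadditivity, and the variational principle for $h$ at $\beta/2$:
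\[
\varrho(H_\Lambda)-\varrho'(H_\Lambda)\le\beta^{-1}\big(\mathsf S(\varrho)-\mathsf S(\varrho')\big)\le\beta^{-1}\mathsf S(\varrho_x)\le\tfrac12e+\beta^{-1}\ln\Tr e^{-\beta h/2}.
\]
All entropies are finite because the energies are. Thus $e\le4(e_0+2\Delta c_\varepsilon+\beta^{-1}\ln\Tr e^{-\beta h/2})$.
\end{proof}

Fix numbers $a_x>0$ with $\sum_xa_x=1$. For any state on $\cB(\XX)$ put $\cW(\omega)=\sum_xa_x\omega(h_x)$, where $\omega(h_x)=\sup_n\omega(\min(h_x,n))$. This functional is affine and weak-* lower semicontinuous. Let $\cS_r=\{\omega:\cW(\omega)\le r\}$.

\begin{lemma}\label{lCompact}
For $r<\infty$ the set $\cS_r$ is weak-* compact and metrizable, and it consists of locally normal states. The set $K_\beta\cap\cS_r$ is compact as well.
\end{lemma}

\begin{proof}
Compactness follows from semicontinuity. Let $\omega\in\cS_r$, and let $\Pi$ be the product over $x\in\Lambda$ of the spectral projections of $h_x$ for $[0,n]$. It has finite rank on $\cH_\Lambda$, and $\omega(1-\Pi)\le\sum_{x\in\Lambda}r/(na_x)$. So on $\cB(\cH_\Lambda)$ the state $\omega$ is the norm limit of the normal functionals $\omega(\Pi\,\cdot\,\Pi)$, and hence is normal. Locally normal states are determined by their values on the separable algebra $\cK(\XX)$, which gives metrizability. Finally, \eqref{KMS} is preserved under limits of sequences, by dominated convergence.
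\end{proof}

\begin{proposition}\label{pKMS}
Consider any model of class (H) or (A), and let $0<\beta<\infty$.
\begin{itemize}
\item[(i)] For any sequence $\Lambda_n\nearrow\XX$, every weak-* limit point of the states $\omega_\beta^{\Lambda_n}$ is a locally normal KMS state for $\alpha$.
\item[(ii)] There exist locally normal primary KMS states for $\alpha$. Their restrictions to the resolvent algebra are regular and primary.
\end{itemize}
\end{proposition}

\begin{proof}
(i) By Lemma~\ref{lEnergy} the states lie in some $\cS_r$. So a limit point $\omega$ is locally normal and is the limit of a subsequence. The pair $\omega_\beta^{\Lambda_n},\alpha^{\Lambda_n}$ satisfies \eqref{KMS} for operators in $\cB(\cH_{\Lambda_n})$. For fixed $A,B\in\cA(\XX)$ it therefore satisfies \eqref{KMS} up to an error which tends to zero. Along the subsequence, $\omega_\beta^{\Lambda_n}(A\alpha_t^{\Lambda_n}(B))\to\omega(A\alpha_t(B))$, and likewise with the factors interchanged. Dominated convergence gives \eqref{KMS} for $\omega$.

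(ii) By (i) and Lemma~\ref{lCompact}, the functional $\cW$ attains a finite minimum $r_0$ on $K_\beta$. As $\cW$ is affine, $K_\beta\cap\cS_{r_0}$ is a nonempty compact face of $K_\beta$. By the Krein--Milman theorem it has an extreme point $\omega$, which is then extreme in $K_\beta$.

Let $(\pi,\cH,\Omega)$ be its GNS representation, and suppose that $Z\ne0,1$ is a central projection of $\pi(\cA(\XX))''$. Both sides of \eqref{KMS} extend to normal functionals of $\pi(A)$, so we may replace $\pi(A)$ by $Z\pi(A)$ or $(1-Z)\pi(A)$. Hence the nonzero vectors $Z\Omega$ and $(1-Z)\Omega$ define two different elements of $K_\beta$, of which $\omega$ is a mixture. This contradicts extremality, so $\omega$ is primary.
\end{proof}

For the class (H), part (ii) is the statement of \cite[Prop.~4.7]{Bu} without the condition on $\beta\|V\|$.

\section{Ground states}

A locally normal state $\omega$ is a ground state for $\alpha$ if
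\begin{equation}\label{GS}
\int f(t)\,\omega(A\alpha_t(B))\,dt=0,\qquad A,B\in\cA(\XX),
\end{equation}
for all Schwartz functions $f$ such that $E\mapsto\int f(t)e^{itE}dt$ has compact support in $(-\infty,0)$. Equivalently, $\omega$ is invariant and the generator of the dynamics in its GNS representation is positive, cf.\ \cite[Prop.~5.3.19]{BrRo}. Let $K_\infty$ be the set of these states. For the class (H), the existence statement below is due to Buchholz \cite[Prop.~5.3]{Bu}.

\begin{proposition}\label{pGS}
Consider any model of class (H) or (A). For $\Lambda_n\nearrow\XX$, every weak-* limit point of the states $\omega_\infty^{\Lambda_n}$ is a locally normal ground state. There exist locally normal ground states which are pure, and their restrictions to the resolvent algebra are regular and pure.
\end{proposition}

\begin{proof}
Lemma~\ref{lEnergy} includes the case $\beta=\infty$, and \eqref{GS} passes to limits in the same way as \eqref{KMS}. This proves the first statement. Minimizing $\cW$ as before, we obtain an extreme point $\omega$ of $K_\infty$. In its GNS representation, \eqref{GS} means that $\int f(t)\pi(\alpha_t(B))\Omega\,dt=0$. If $Z$ is a projection in the commutant, the same relation holds for $Z\Omega$ and $(1-Z)\Omega$. For $Z\ne0,1$ this would decompose $\omega$ into two different elements of $K_\infty$. So $\pi$ is irreducible.
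\end{proof}

\section{Borderline dynamics}

We show now that the conditions on the degree of $U$ in Proposition~\ref{pDyn} cannot be weakened.

\subsection{Quartic potentials}

If $k=2$, a highly excited oscillator transfers a momentum of order one within an arbitrarily short time. We make this precise by a classical limit in the manner of Hepp \cite{He}.

\begin{lemma}
Let $k=2$ and let $J_{xy}\ne0$ for some edge. Then there is a compact operator $A$ at $x$ for which $t\mapsto\alpha_t(A)$ is not norm continuous. Moreover, $\cK(\XX)$ is not stable under $\alpha$.
\end{lemma}

\begin{proof}
Fix $\Lambda\ni x,y$ and a normalized Gaussian $\varphi$. Let $\Psi_\mu$ be the product vector with factor $e^{i\mu^2Q}\varphi$ at $y$ and $\varphi$ at the other sites. Put $\Psi_\mu(s)=e^{-isH_\Lambda/\mu}\Psi_\mu$ for $0\le s\le1$.

Let $f\in C_c^\infty(\RR^2)$ and, at any site $z$, let $T_u=\Op_\mu(f\circ\mathsf F^\mu_{s-u})$. By \eqref{hcomm} and \eqref{dressed}, the derivative of $u\mapsto\alpha^\Lambda_{u/\mu}(\wt T_u)$ has norm at most $C\mu^{-2}$ on $[0,s]$. Hence
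\[
\|\alpha^\Lambda_{s/\mu}(\Op_\mu(f))-\Op_\mu(f\circ\mathsf F_s^\mu)\|\le C\mu^{-2}.
\]
Since $W_\mu(\zeta)\to1$ strongly, it follows that
\[
\big(\Op_\mu(f)_z-f(q_z(s),p_z(s))\big)\Psi_\mu(s)\to0,\qquad (q_z(s),p_z(s))=\mathsf F_s^\infty(0,\delta_{zy}).
\]
Apply this to a function $f$ which equals $1$ at that point, and to $(q-q_z(s))f$. One finds that the distribution of $Q_z/\mu$ in $\Psi_\mu(s)$ converges to the point mass at $q_z(s)$. Its fourth moment is bounded, by conservation of energy. Thus $\|(Q_z/\mu-q_z(s))\Psi_\mu(s)\|\to0$, boundedly in $s$. Note that $q_z=0$ for $z\ne y$.

Put $\gamma(u)=J_{xy}\int_0^uq_y(u')\,du'$. Since $q_y'(0)=1$, we can fix $s$ with $\gamma(s)\ne0$. Let $A$ be the projection onto $\varphi$ at $x$, and let $A(u)$ be its conjugate by $e^{i(\gamma(u)-\gamma(s))Q_x}$. With $F=\sum_zJ_{xz}Q_z$, the derivative of $\langle\Psi_\mu(u),A(u)\Psi_\mu(u)\rangle$ is the expectation value in $\Psi_\mu(u)$ of
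\[
i\mu^{-1}[h_x,A(u)]-i[Q_x,A(u)]\big(F/\mu-\gamma'(u)\big),
\]
and so tends to zero boundedly. Integrating from $0$ to $s$ gives
\[
\lim_{\mu\to\infty}\langle\Psi_\mu,\alpha^\Lambda_{s/\mu}(A)\Psi_\mu\rangle=|\langle\varphi,e^{i\gamma(s)Q}\varphi\rangle|^2<1=\langle\Psi_\mu,A\Psi_\mu\rangle .
\]
The limit does not depend on $\Lambda$. By Proposition~\ref{pDyn}(i), the orbit $t\mapsto\alpha_t(A)$ is therefore discontinuous at $0$.

Suppose that this orbit lies in $\cK(\XX)$, and let $T_j$ be a dense sequence in that algebra. The functions $t\mapsto\|\alpha_t(A)-T_j\|$ are lower semicontinuous, being locally uniform limits of such functions. For any $\varepsilon>0$, the closed sets on which they are at most $\varepsilon$ cover $\RR$. By Baire's theorem one of these sets contains an interval. Then $\|\alpha_t(A)-A\|\le2\varepsilon$ for all small $t$, contradicting the discontinuity.
\end{proof}

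\subsection{Quadratic potentials}

If $k=1$, the frequency does not grow with the amplitude, and norm convergence is lost. The following translation argument is of the kind used in \cite{Ka}.

\begin{lemma}
Let $\XX=\ZZ^d$, $U(q)=\varpi^2q^2/2$ and $J_{xy}=J$ on all edges, where $0<2dJ<\varpi^2$. Let $\Lambda_n=\{-n,\dots,n\}^d$, and let $A$ be a compact operator at the origin. For all but countably many $t$, one has $\|\alpha_t^{\Lambda_{n+1}}(A)-\alpha_t^{\Lambda_n}(A)\|\ge\|A\|$ for every $n$.
\end{lemma}

\begin{proof}
Let $M$ be the matrix of force constants in $\Lambda_{n+1}$ and let $y=(n+1,0,\dots,0)$. The coefficient of $Q_y$ in $\alpha_t^{\Lambda_{n+1}}(Q_0)$ is $(\cos t\sqrt M)_{0y}$. This function is analytic in $t$ and is not identically zero, since $(M^{n+1})_{0y}=(-J)^{n+1}$. Let $t$ avoid its zeros. Conjugation with $e^{isP_y}$ leaves $\alpha_t^{\Lambda_n}(A)$ fixed. In $\alpha_t^{\Lambda_{n+1}}(A)$ it replaces $A$ by a translate in phase space, which moves to infinity as $s\to\infty$ and hence tends weakly to zero. The statement follows from the weak lower semicontinuity of the norm.
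\end{proof}

\section{Conclusions}

We have seen that the oscillating lattice systems of \cite{Bu} have regular primary equilibrium states at all temperatures. The same holds for anharmonic crystals with harmonic couplings, whose dynamics we have constructed as a norm limit. Although their interaction is unbounded, these crystals have a finite speed of propagation which does not depend on the state. The anharmonicity is what makes the norm limit exist. For the coupled models on $\ZZ^d$, the limit on $\cK$ fails in degree two, exists but leaves $\cK$ in degree four, and defines a C*-dynamical system on $\cK$ in every higher degree.

Several questions are not settled here. For the anharmonic crystals we do not claim that the full resolvent algebra is stable; the dynamics acts on its weak closure in the equilibrium and ground state representations. We have also not combined harmonic couplings with rough potentials $V\in C_0$. Particles with several components are covered if the anharmonic part of the one-site potential is a sum $\sum_jU(q_j)$, since one may then enlarge the graph. For other potentials in several variables, our use of periodic classical motion has no immediate substitute. Finally, we have not studied the uniqueness of the KMS states. With the dynamics at hand, one can now ask whether they correspond exactly to the Euclidean Gibbs measures of \cite{AKKR}, for which phase transitions are known to occur.

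\end{document}
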